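\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\def\cC{{\mathcal C}}\def\cK{{\mathcal K}}\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}\def\cE{{\mathcal E}}\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}\def\fc{{\mathfrak c}}\def\sS{{\mathsf S}}
\def\ls{\lesssim}\def\ez{\epsilon}\def\dz{\delta}\def\lz{\lambda}
\def\wh{\widehat}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Cdim}{Confdim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Triviality of Besov Spaces and\\ the Conformal Dimension of Hyperbolic Groups}
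\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract}\quad
Every hyperbolic group of conformal dimension $Q>1$ has a quasiconvex subgroup whose boundary has the combinatorial $Q$-Loewner property. On that boundary, the conformally invariant Besov space with exponent $p\ge1$ is trivial exactly when $p\le Q$. Hence the conformal dimension is the largest critical exponent of the $\ell_p$-cohomology of a quasiconvex subgroup.
\end{minipage}
\end{center}

\section{Introduction}

Let $(X,d)$ be a compact metric space which is {\it Ahlfors $n$-regular}: it carries a Borel measure $\mu$ with $\mu(B(\xi,r))\sim r^n$ for $\xi\in X$ and $0<r\le\diam X$. Its {\it conformal dimension} $\Cdim X$ is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to $X$. We use the Besov spaces of \cite{gkz}.

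\begin{defn}
For $s>0$, $p\in[1,\infty)$ and $q\in(0,\infty]$, the space $\dot B^s_{p,q}(X)$ consists of those $u\in L^p(X)$ for which
\begin{equation}\label{besov}
r\mapsto r^{-s}\Big(\int_X\frac1{\mu(B(\xi,r))}\int_{B(\xi,r)}|u(\xi)-u(\eta)|^p\,d\mu(\eta)\,d\mu(\xi)\Big)^{1/p}
\end{equation}
belongs to $L^q((0,\infty),dr/r)$. It is {\it trivial} if all its elements are constant.
\end{defn}

Gogatishvili, Koskela and Zhou \cite[Theorem 4.1]{gkz} showed that a weak $(1,p)$-Poincar\'e inequality, $p>1$, makes $\dot B^1_{p,q}(X)$ trivial for all $q<\infty$. They also examined to what extent such an inequality is necessary. The case $p=q=n$ is due to Bourdon and Pajot \cite{bp}, who proved in addition that $\dot B^{n/p}_{p,p}(X)$ is a quasisymmetric invariant, nontrivial for $p>\Cdim X$. If $X$ is the boundary of a nonelementary hyperbolic group $G$, they identified this space, modulo constants, with the cohomology $\ell_pH^1(G)$. Thus
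$$p(G)\equiv\sup\{p\ge1:\ \dot B^{n/p}_{p,p}(\partial G)\ \mbox{is trivial}\}\le\Cdim\partial G,$$
with equality if $\partial G$ is a Loewner space in the sense of \cite{hk}. The inequality can be strict \cite{bp,bk15}.

The purpose of this paper is to show that the conformal dimension of a hyperbolic group, when it exceeds one, is nevertheless always a triviality threshold, and that a discrete Loewner estimate is always responsible. One only has to pass to a subgroup. The relevant estimate was introduced in \cite{k,bk13}.

\begin{defn}\label{clp}
Cover $X$ by the balls of radius $r$ centered at a maximal $r$-separated set. For $A,B\subset X$, let $\Mod_Q(A,B,r)$ be the infimum of $\sum\rho^Q$ over the nonnegative functions $\rho$ on the cover such that, for each curve joining $A$ to $B$, the sum of $\rho$ over the balls meeting the curve is at least $1$. An arcwise connected $X$ has the {\it combinatorial $Q$-Loewner property} if there are positive increasing functions $\phi,\psi$ on $(0,\infty)$, with $\psi(0+)=0$, such that
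$$\phi(t)\le\Mod_Q(A,B,r)\le\psi(t),\qquad t=\frac{\min\{\diam A,\diam B\}}{\dist(A,B)},$$
for all disjoint continua $A,B$ and all $0<r\le\min\{\diam A,\diam B\}$.
\end{defn}

This property is a quasisymmetric invariant, and $Q$-Loewner spaces have it \cite[Theorem 2.6]{bk13}. Our main results are the following.

\begin{thm}\label{t1}
Let $G$ be a hyperbolic group with $Q\equiv\Cdim\partial G>1$. Then $G$ has a one-ended quasiconvex subgroup $H$ such that $\Cdim\partial H=Q$ and $\partial H$ has the combinatorial $Q$-Loewner property.
\end{thm}

Let $X$ be the limit set of the subgroup $H$ that we construct, with a visual metric of $\partial G$. It is quasisymmetric to $\partial H$, and Ahlfors $n$-regular for some $n$ by \cite{co}.

\begin{thm}\label{t2}
(i) For $p\in[1,\infty)$, $\dot B^{n/p}_{p,p}(X)$ is trivial if and only if $p\le Q$.

(ii) For $q\in(0,\infty]$, $\dot B^{n/Q}_{Q,q}(X)$ is trivial if and only if $q<\infty$.
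\end{thm}

This gives a cohomological formula for the conformal dimension. Below, $b_1^{(2)}$ is the first $\ell^2$-Betti number.

\begin{cor}\label{c1}
Let $G$ be a nonelementary hyperbolic group, and let $H$ range over its one-ended quasiconvex subgroups.

(i) If $\Cdim\partial G>1$, then $\Cdim\partial G=\max_Hp(H)$.

(ii) $\Cdim\partial G<2$ if and only if $b_1^{(2)}(H)>0$ for all $H$.
\end{cor}

It also gives a criterion for the combinatorial Loewner property which needs no reflection symmetry.

\begin{cor}\label{c2}
The boundary of a hyperbolic group $G$ has the combinatorial Loewner property in each of the following cases.

(i) $\Cdim\partial G>1$, and $\Cdim\partial H<\Cdim\partial G$ for all one-ended quasiconvex subgroups $H$ of infinite index.

(ii) $G$ is the mapping torus of a fully irreducible atoroidal automorphism of a nonabelian free group of finite rank.
\end{cor}

\begin{rem}
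(i) The closest earlier work is that of Bourdon and Kleiner \cite{bk13} on Coxeter groups. Using reflections, they showed that the nontrivial classes of points not separated by continuous Besov functions are limit sets of parabolic subgroups. They also proved a version of Corollary \ref{c2}(i) for these groups, under an additional condition on the intersections of such limit sets. They expected that failure of the combinatorial Loewner property would always come with some other invariant structure. Theorem \ref{t1} provides such a structure whenever the conformal dimension exceeds one.

(ii) Carrasco and Mackay \cite{cm} proved that if $G$ splits over elementary subgroups and $Q>1$, then some vertex group has conformal dimension $Q$. For one-ended $G$, Theorem \ref{t1} gives another proof. Indeed, $\partial H$ has no local cut points \cite[Proposition 2.5]{bk13}, so $H$ does not split over an elementary subgroup \cite{bo}.

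(iii) For groups with $2$-sphere boundary, a modulus proof of Cannon's conjecture is presented in the recent preprint \cite{oai}. We do not use it.

(iv) We do not claim that the conformal dimension of $\partial H$ is attained. For self-similar spaces, attainment does not follow from the combinatorial Loewner property \cite{ae}.
\end{rem}

The proof studies invariant families of continua which we call laminations. Section 2 collects modulus estimates. Section 3 uses an entropy argument to show that, apart from finitely many exceptions, a path in a leaf can almost be retraced from the position of the leaf as seen from the end of the path. In Section 4 we deduce that a minimal lamination carrying the conformal dimension comes from a quasiconvex subgroup. In Section 5, minimality yields an inequality of Poincar\'e type. Sections 6 and 7 complete the proofs.

We write $A\ls B$ for $A\le CB$, and $A\sim B$ for $A\ls B\ls A$. The positive constants $C,c$ may change at each occurrence. The oscillation of $u$ on $A$ is $\osc(u,A)$, and $\osc(u,\emptyset)=0$.

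\section{Moduli of families of continua}

Fix $G$ with $Q=\Cdim\partial G>1$. A one-ended vertex group of the Stallings--Dunwoody decomposition has the same conformal dimension; see \cite[Theorem 1.3]{cm}. So we assume that $Z\equiv\partial G$ is connected.

Let $|x-y|=|x^{-1}y|$ be a word metric, $S_k=\{x:|x|=k\}$ and $\overline G=G\cup Z$. Gromov products are based at $1$ unless indicated. Fix a visual metric $d(\xi,\eta)\sim a^{-(\xi|\eta)}$ with $\diam Z\le1$. For $x\in G$ choose $\xi_x\in Z$ with $(x|\xi_x)\ge|x|-C$, and put
$$r_x=C_0a^{-|x|},\qquad B_x=B(\xi_x,r_x).$$
Here $C_0\ge4$ is so large that the open balls $\frac12B_x$, $x\in S_k$, cover $Z$. Any fixed dilates of these balls have bounded overlap. Since $a^{-(\xi|z)}\sim r_z+d(\xi,\xi_z)$, a change of base point gives
\begin{equation}\label{dist}
d(z^{-1}\xi,z^{-1}\eta)\sim\frac{r_z\,d(\xi,\eta)}{[r_z+d(\xi,\xi_z)]\,[r_z+d(\eta,\xi_z)]}.
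\end{equation}

Let $\cK$ be the space of nondegenerate continua in $Z$ with the Hausdorff metric. For $K\in\cK$, set
$$W_\dz(K)=\{x\in G:\ \diam x^{-1}K\ge\dz\}.$$
For small $\dz$, this set is within Hausdorff distance $C(\dz)$ of the union of the geodesics with both ends in $K$. It is therefore uniformly quasiconvex, with limit set $K$.

Fix a small $\dz_0$, write $W=W_{\dz_0}$, and call the points of $W(K)$ the {\it windows} of $K$. For $\cC\subset\cK$, let $\cC_0=\{K\in\cC:\diam K\ge\dz_0\}$. The space $\cK_0$ is compact. Fix $l_0$ with $4C_0a^{-l_0}<\dz_0$. By \eqref{dist}, the following hold if $\dz_0$ is small enough.

\smallskip
(W1) If $K$ meets $B_z$ and $\diam K>4r_z$, then $K\cap\overline{2B_z}$ contains a continuum of which $z$ is a window. In particular, $W(K)$ grows exponentially.

(W2) Each window of $K\in\cK_0$ is within bounded distance of some $z$ with $|z|\ge l_0$ and $B_z\cap K\ne\emptyset$.
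\smallskip

Let $\Gamma\subset\cK$ and $p\in[1,Q+1]$. We use two moduli. The first, $\Mod_{p,k}(\Gamma)$, is the infimum of $\sum\rho^p$ over $\rho:S_k\to[0,\infty)$ with $\sum_{B_x\cap K\ne\emptyset}\rho(x)\ge1$ for all $K\in\Gamma$. This condition on $K$ is open. The second, $\md_p(\Gamma)$, is the infimum of $\sum\rho^p$ over $\rho:G\to[0,\infty)$ such that $\sum_{x\in A}\rho(x)\ge1$ whenever finitely many balls $B_x$, $x\in A$, cover a member of $\Gamma$. In both cases we call $\rho$ {\it admissible}. Both moduli are monotone and finitely subadditive, and $\md_p\ge\sum_k\Mod_{p,k}$.

The next lemma is a variant of the submultiplicativity estimate of \cite{bk13}.

\begin{lem}\label{chain}
Let $E\subset G$ be finite, $l=\max_E|z|$, and suppose that the balls $3B_z$, $z\in E$, have overlap at most $\kappa$. Let $\varphi:E\to[0,\infty)$ and $\Gamma,\Gamma_z\subset\cK$. Assume that, for each $K\in\Gamma$, the sum of $\varphi(z)$ over those $z$ for which $K\cap\overline{2B_z}$ contains a member of $z\Gamma_z$ is at least $1$. Then
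\begin{align*}
\Mod_{p,k}(\Gamma)&\le C(\kappa)\sum_{z\in E}\varphi(z)^p\Mod_{p,k-|z|}(\Gamma_z)\qquad(k\ge l),\\
\md_p(\Gamma)&\le\#\{x:|x|<l\}+C(\kappa)\sum_{z\in E}\varphi(z)^p\md_p(\Gamma_z).
\end{align*}
\end{lem}

\begin{proof}
Fix $z\in E$. Call $x$ and $y$ related if $|x|=|y|+|z|$ and $B_x\cap zB_y\cap\overline{2B_z}\ne\emptyset$. By \eqref{dist}, each $x$ is related to boundedly many $y$, and conversely. Given $\rho_z$ admissible for $\Gamma_z$, let $\rho^z(x)$ be the sum of $\rho_z(y)$ over the related $y$. Then $\sum(\rho^z)^p\ls\sum\rho_z^p$, and $\rho^z(x)\ne0$ implies $\xi_x\in3B_z$.

If balls $B_x$ with $|x|\ge l$ cover $K'\subset\overline{2B_z}$, then the related balls cover $z^{-1}K'$. Hence $\rho=\sum_z\varphi(z)\rho^z$ is admissible for $\Gamma$, provided that for $\md_p$ we reset $\rho(x)=1$ when $|x|<l$. At each $x$ at most $\kappa$ terms of this sum are nonzero, and the estimates follow.
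\end{proof}

For the rest of this section, $\cC\subset\cK$ is nonempty and satisfies

\smallskip
(L1) $\cC$ is closed in $\cK$, is $G$-invariant, and contains all nondegenerate subcontinua of its members.
\smallskip

\noindent Put $M_{p,k}=\Mod_{p,k}(\cC_0)$. Lemma \ref{chain} and (W1) give $M_{p,k+l}\le C_1M_{p,k}M_{p,l}$ for $l\ge l_0$, with $C_1$ independent of $\cC$ and $p$. Therefore $\lz_p(\cC)\equiv\lim_kM_{p,k}^{1/k}$ exists, and
\begin{equation}\label{fekete}
M_{p,l}\ge C_1^{-1}\lz_p(\cC)^l\qquad(l\ge l_0).
\end{equation}

\begin{lem}\label{small}
Let $\Gamma$ consist of the members of $\cC$ which meet $B(\zeta,r)$ and have diameter at least $R\ge Cr$. Then
\begin{align*}
\Mod_{p,k}(\Gamma)&\le C[\log(R/r)]^{1-p}\sup_jM_{p,j}\qquad(a^{-k}\le r),\\
\md_p(\Gamma)&\le C(r)+C[\log(R/r)]^{1-p}\md_p(\cC_0).
\end{align*}
\end{lem}

\begin{proof}
Take $I\sim\log(R/r)$ radii $R_i$ between $10aC_0r$ and $R/3$, with $R_{i+1}=4R_i$. For each $i$, take the boundedly many $z$ such that $r_z\le R_i/10<ar_z$ and $B_z$ meets $\{d(\zeta,\cdot)=R_i\}$. Every $K\in\Gamma$ meets one of these balls for each $i$. Apply Lemma \ref{chain} with $\varphi=1/I$ and $\Gamma_z=\cC_0$.
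\end{proof}

\begin{lem}\label{crit}
(i) $\lz_Q(\cK)\ge1$.

(ii) If $p>Q$, then $\lz_p(\cC)<1$ and $\md_p(\cC_0)<\infty$.

(iii) If $\lz_Q(\cC)\ge1$, then $\lz_p(\cC)\to1$ and $\md_p(\cC_0)\to\infty$ as $p\downarrow Q$.
\end{lem}

\begin{proof}
By the theorem of Keith--Kleiner and Carrasco \cite{ca} (see \cite[Section 2]{bk15}), $Q$ is the infimum of those $p$ for which $\Mod_{p,k}$ of the family of curves of diameter at least $\dz_0$ tends to $0$. If $\lz_Q(\cK)<1$, then $C_1M_{p,l}<1$ for some $l\ge l_0$ and some $p<Q$. By \eqref{fekete}, this contradicts that theorem.

For (ii), take a $p'$-regular metric $d'$ quasisymmetric to $d$, with $p'<p$. Then $\rho(x)=C\diam_{d'}B_x$ is admissible for $\md_p(\cK_0)$. The sums $\sum_{S_k}\rho^{p'}$ are bounded. Also $\max_{S_k}\rho$ decays exponentially, since quasisymmetric maps of $Z$ are H\"older continuous. So $\sum_{S_k}\rho^p$ decays exponentially.

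For (iii), H\"older's inequality gives $M_{Q,k}\le M_{p,k}^{Q/p}(\#S_k)^{1-Q/p}$. Moreover, $\md_p(\cC_0)\ge\sum_kM_{p,k}$, and $M_{p,k}\to M_{Q,k}\ge1/C_1$ for each $k\ge l_0$.
\end{proof}

\begin{lem}\label{supp}
Let $m$ be a monotone, finitely subadditive function on the subsets of $\cC_0$, with $m(\emptyset)=0$ and $m(\cC_0)=1$. Suppose that $m(\Gamma)\le C\lz^{-l}\Mod_{p,l}(\Gamma)$ for all $\Gamma$ and all $l\ge l_0$. Let $\spt m$ consist of the $K$ all of whose neighborhoods have $m>0$. Then $\Mod_{p,l}(\spt m)\ge\lz^l/C$ for $l\ge l_0$.
\end{lem}

\begin{proof}
By compactness, $m=1$ on every open set containing $\spt m$. A function admissible for $\spt m$ is admissible for such an open set.
\end{proof}

The members of $\spt m$ play the role of the thick paths in \cite{bk05}.

\section{Laminations}

A set $E\subset G$ is {\it subexponential} if $\#(E\cap S_k)\le e^{o(k)}$. Write $W_\dz(\cU)=\bigcup_{K\in\cU}W_\dz(K)$. Consider the following condition on $\cC$.

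\smallskip
(L2) If $K,K'\in\cC$ and $K\cup K'\notin\cC$, then $K$ and $K'$ have neighborhoods $\cU,\cU'$ in $\cC$ such that $W_\dz(\cU)\cap W_\dz(\cU')$ is subexponential for all $\dz>0$.
\smallskip

\noindent For disjoint $K,K'$ this is automatic, since the intersection is then finite by \eqref{dist}.

Assume (L1) and (L2). By (W1), if two members of $\cC$ share a nondegenerate continuum, their union is in $\cC$. Hence the members containing a given $K\in\cC$ form a directed family, and the closure $\wh K$ of their union belongs to $\cC$. We call $\wh K$ the {\it leaf} of $K$.

If $K_i\to K$, then every limit point of $\wh K_i$ is contained in $\wh K$. So $K\mapsto\wh K$ is Borel, and the relation $\wh K=\wh{K'}$ is closed. The quotient $T$ of $\cC_0$ by this relation is compact and metrizable. As a Borel space, $T$ is the set of leaves of diameter at least $\dz_0$, but we always give it the quotient topology. For $x\in W(K)$, we call $x^{-1}\wh K\in T$ the {\it type} of $K$ at $x$.

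\begin{defn}
A nonempty family $\cC\subset\cK$ is a {\it lamination} if it satisfies (L1), (L2) and

\smallskip
(L3) there is a Borel $G$-equivariant map assigning to each pair of distinct leaves $L,L'$ a probability measure $\fc(L,L')$ on $\overline G$, called their {\it center}.
\end{defn}

The family $\cK$ is a lamination with the single leaf $Z$. Two disjoint continua $K,K'$ always have a natural center: the uniform measure on the finite set where $\dist(\cdot,W(K))+\dist(\cdot,W(K'))$ is minimal.

Fix a lamination $\cC$. A {\it list of size $J$} is a Borel map from $T$ to the subsets of $G$ with at most $J$ elements. The aim of this section is the following result.

\begin{thm}\label{key}
There are an integer $N_0\ge l_0$, a finite set $F\subset T$ and, for infinitely many integers $t$, lists $\Phi_t$ of size $2^{t/2}$ with the following property. If $K\in\cC_0$ and $\wh K\notin F$, then at least $2^{t-1}$ points $z\in S_{N_0t}$ satisfy
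$$B_z\cap K\ne\emptyset\quad\mbox{and}\quad z^{-1}\in\Phi_t(z^{-1}\wh K).$$
\end{thm}

We first place binary trees among the windows. Let $\mathbb T$ be the set of finite binary words, with its tree metric.

\begin{lem}\label{tree}
There is $N_0\ge l_0$ such that, with $N=2N_0$, each $K\in\cK_0$ admits a map $\tau:\mathbb T\to W(K)$ satisfying
\begin{equation}\label{bilip}
\tau(\emptyset)=1,\qquad|v-v'|\le|\tau(v)-\tau(v')|\le N|v-v'|,
\end{equation}
and also $|\tau(v)|=N_0|v|$ and $B_{\tau(v)}\cap K\ne\emptyset$.
\end{lem}

\begin{proof}
Since $K$ is connected, we can choose $\zeta_v\in K$ with $\zeta_{v0}=\zeta_v$ and $d(\zeta_{v1},\zeta_v)=\frac12\dz_0a^{-N_0|v|}$. Choose $\tau(v)\in S_{N_0|v|}$ with $\zeta_v\in B_{\tau(v)}$. If $a^{N_0}\ge10$, then $(\tau(v)|\tau(v'))=N_0|v\wedge v'|+O(1)$, where $v\wedge v'$ is the longest common prefix and the error does not depend on $N_0$. So $|\tau(v)-\tau(v')|=N_0|v-v'|+O(1)$, and any large $N_0$ works.
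\end{proof}

A {\it tree} is a pair $(K,\tau)$, where $K\in\cC_0$ and $\tau:\mathbb T\to W(K)$ satisfies \eqref{bilip}. Let $\Omega$ be the compact space of pairs $(K,\omega)$, where $K\in\cC_0$, $\omega_i\in W(K)$ for $i\ge0$, $\omega_0=1$, and $|i-j|\le|\omega_i-\omega_j|\le N|i-j|$. The maps
$$\sS(K,\omega)=\big(\omega_1^{-1}K,(\omega_1^{-1}\omega_{i+1})_i\big)\in\Omega,\qquad L_i(K,\omega)=\omega_i^{-1}\wh K\in T$$
are continuous. A uniformly random ray in a tree defines a probability measure $P_{K,\tau}$ on $\Omega$. Given the first $i$ steps of the ray, the law of $\sS^i(K,\omega)$ is again of this form. An $\sS$-invariant probability measure $\nu$ is {\it spread} if $\nu(\omega_t=g)\le2^{-t}$ for all $t$ and $g$.

For a probability measure $\fc$ on $\overline G$ and $R>0$, put
$$O_R(g)=\{\zeta\in\overline G:(\zeta|1)_g\le R\},\qquad\Psi_R(\fc)=\{g\in G:\fc(O_R(g))\ge1/2\}.$$
The sets $O_R(g)$, $g\in S_k$, have overlap at most $C(R)$. So $\#(\Psi_R(\fc)\cap S_k)\le2C(R)$. Note that
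\begin{equation}\label{back}
y^{-1}\in\Psi_R(y^{-1}\fc)\quad\Longleftrightarrow\quad\fc(\{\zeta:(\zeta|y)\le R\})\ge1/2.
\end{equation}
By hyperbolicity, $\min\{(\zeta|y),(\zeta|y')\}\le(y|y')+C$. Consequently,
\begin{equation}\label{dich}
(y|y')\le R-C\quad\Longrightarrow\quad y^{-1}\in\Psi_R(y^{-1}\fc)\ \mbox{ or }\ y'^{-1}\in\Psi_R(y'^{-1}\fc).
\end{equation}

\begin{lem}\label{atoms}
If $\nu$ is spread, then the law of $L_0$ under $\nu$ is purely atomic.
\end{lem}

\begin{proof}
Pass to the natural extension, in which $\omega$ is indexed by $\mathbb Z$. The increments $s_i=\omega_{i-1}^{-1}\omega_i$ form a stationary process with finitely many values. By stationarity, $\nu(\omega_{-t}=g)\le2^{-t}$ as well.

Cover the pairs of members of $\cC_0$ with distinct leaves by countably many products $\cU_j\times\cU_j'$ as in (L2). Put $E_j=W(\cU_j)\cap W(\cU_j')$. If two points with distinct leaves have the same future $(\omega_t)_{t\ge0}$, then this future stays in a single $E_j$. That event is null, because $\nu(\omega_t\in E_j)\le e^{o(t)}2^{-t}$. So $L_0$ is almost surely a function of $(s_i)_{i>0}$. In the same way, it is a function of $(s_i)_{i\le0}$.

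Let $w=(s_i)_{-t<i\le t}$. Let $h$ be the entropy of the process $(s_i)$, and let $I$ denote mutual information. Then
$$I(w;L_t)\le I(w;(s_i)_{i>t})={\rm Ent}(w)-2th=o(t),$$
and likewise $I(w;L_{-t})=o(t)$. Take two copies of the system which have the same $w$ and are conditionally independent given $w$. Denote their types by $L_i$ and $L_i'$. Conditional independence gives
$$I(w;(L_{\pm t},L_{\pm t}'))\le2I(w;L_{\pm t})=o(t).$$

Let $\Theta_\pm$ be the event that $L_{\pm t}\ne L'_{\pm t}$ and $\omega_{\pm t}^{-1}\in\Psi_R(\fc(L_{\pm t},L'_{\pm t}))$. If $w$ and $(L_{\pm t},L'_{\pm t})$ were independent, this event would have probability at most $Ct2^{-t}$. The data processing inequality for relative entropy therefore gives
$$P(\Theta_\pm)\log\frac{2^t}{Ct}\le I(w;(L_{\pm t},L_{\pm t}'))+\log2=o(t).$$
So $P(\Theta_\pm)\to0$. The products $(\omega_t|\omega_{-t})$ are bounded, since $\omega$ is a quasigeodesic. For a large fixed $R$, \eqref{dich} and the equivariance of $\fc$ show that $\{L_0\ne L_0'\}\subset\Theta_+\cup\Theta_-$. Thus $P(L_0=L_0')\to1$.

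Since $w$ takes finitely many values, the conditional laws of $L_0$ are absolutely continuous with respect to its law. Hence $P(L_0=L_0')$ is at most the total mass of the atoms, and this mass is $1$.
\end{proof}

Put $\Delta=\#\{g:|g|\le N\}$.

\begin{lem}\label{step}
For each $\ez>0$ there are $t\ge4$, a finite set $F_0\subset T$ and a list $\Phi$ of size $2^{\ez t}$ such that, for all trees,
$$P_{K,\tau}\big(L_0,\dots,L_t\notin F_0\ \mbox{ and }\ \omega_t^{-1}\notin\Phi(L_t)\big)\le\ez.$$
\end{lem}

\begin{proof}
Let $\eta>0$ be small. By the Morse lemma, $(\tau(v)|\tau(v'))\le N|v\wedge v'|+C$. So, for fixed $\zeta$, all $v$ with $(\zeta|\tau(v))>R$ share a prefix of length at least $R/N-C$. By Fubini's theorem and \eqref{back}, we can fix $R$ such that
\begin{equation}\label{away}
P_{K,\tau}\big(\omega_l^{-1}\notin\Psi_R(\omega_l^{-1}\fc)\big)\le\eta
\end{equation}
for all trees, all $l$ and all $\fc$. Then fix $l\ge1/\eta$ so large that each $\Psi_R(\fc)$ has at most $2^{\eta l}$ elements of length at most $Nl$.

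A {\it marking} consists of finitely many points $A_i\in T$ and disjoint open neighborhoods $U_i$ of them. Put $\alpha(L)=A_i$ for $L\in U_i$. The set
$$O_\alpha=\Big\{L_0,L_l\in\bigcup U_i\ \mbox{ and }\ \alpha(L_l)=\omega_l^{-1}\alpha(L_0)\Big\}$$
is open in $\Omega$. By Lemma \ref{atoms}, each spread $\nu$ satisfies $\nu(O_\alpha)>1-\eta$ for a marking whose points are atoms. The spread measures form a compact set, so finitely many markings suffice, say $J$ of them. Let $F_0$ be the set of all their points.

As $b\to\infty$, every limit of averages $\frac1{lb}\sum_{i<lb}\sS^i_*P_{K,\tau}$, with varying trees, is spread. So, if $b$ is large, then for each tree there are one of our markings $\alpha$ and $r\in\{0,\dots,l-1\}$ with
\begin{equation}\label{avg}
\frac1b\sum_{j<b}P_{K,\tau}\big(\sS^{r+jl}(K,\omega)\in O_\alpha\big)>1-\eta.
\end{equation}
Put $t=l(b+1)$. Let $\Phi_\alpha(L)=\{g\in\Psi_R(\fc(L,\alpha(L))):|g|\le Nl\}$ if $\alpha(L)$ is defined and differs from $L$. Otherwise let $\Phi_\alpha(L)=\emptyset$. Call the block $[i,i+l]$, $i=r+jl$, {\it bad} if $L_i\notin F_0$ and $\omega_{i+l}^{-1}\omega_i\notin\Phi_\alpha(L_{i+l})$.

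The center $\fc(L_i,\alpha(L_i))$, when defined, is known at time $i$. If $\sS^i(K,\omega)\in O_\alpha$, then its translate by $\omega_{i+l}^{-1}\omega_i$ is $\fc(L_{i+l},\alpha(L_{i+l}))$. So \eqref{away} and \eqref{avg} show that the expected number of bad blocks is at most $2\eta b$. With probability at least $1-2\sqrt\eta$, there are at most $\sqrt\eta\,b$ of them.

Suppose this happens and $L_0,\dots,L_t\notin F_0$. We reconstruct $\omega_t$ from $L_t$, working backwards; note that each increment determines the preceding type. We must specify $\alpha$, $r$, the set of bad blocks, the steps in the bad blocks, the $l$ steps outside the blocks, and one element of $\Phi_\alpha$ for each remaining block. The number of possibilities is at most
$$Jl\,2^b\,\Delta^{\sqrt\eta\,lb+l}\,2^{\eta lb}.$$
This is at most $2^{\ez t}$ if $\eta$ is small and $b$ is large. Let $\Phi(L_t)$ consist of the resulting values of $\omega_t^{-1}$.
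\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Define $\kappa$ by $\Delta^\kappa=2^{1/8}$. Apply Lemma \ref{step} with $\ez\le1/8$ and $\ez^\kappa\le1/4$. Divide $[0,tb]$ into $b$ intervals of length $t$. On each of them, the event of Lemma \ref{step} has conditional probability at most $\ez$ given the past. So it occurs on more than $\kappa b$ intervals with probability at most $2^b\ez^{\kappa b}\le2^{-b}$. Backward reconstruction, as above, gives a list $\Phi_{tb}$ of size $2^b2^{\ez tb}\Delta^{\kappa tb}\le2^{tb/2}$ such that
\begin{equation}\label{iter}
P_{K,\tau}\big(L_0,\dots,L_{tb}\notin F_0,\ \omega_{tb}^{-1}\notin\Phi_{tb}(L_{tb})\big)\le2^{-b}.
\end{equation}

Let $F_j=T\cap\{gL:L\in F_0,\ |g|\le Ntj\}$, a finite set. If the first visit to $F_0$ occurs in $(tb,tb+t]$, then $L_{tb}\in F_1$. By \eqref{iter}, this has probability at most
$$2^{-b}+\#F_1\,2^{tb/2}\,2^{-tb}.$$
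Choose $b_0$ so that these numbers sum to at most $1/4$ over $b\ge b_0$, and put $F=F_{b_0}$. If $\wh K\notin F$, no visit occurs up to time $tb_0$. So the ray avoids $F_0$ forever with probability at least $3/4$. For $b\ge2$, \eqref{iter} then gives $\omega_{tb}^{-1}\in\Phi_{tb}(L_{tb})$ with probability at least $1/2$. Apply this to the tree of Lemma \ref{tree}.
\end{proof}

\section{Construction of the subgroup}

Call a lamination $\cC$ {\it critical} if $\lz_Q(\cC)\ge1$.

\begin{thm}\label{fin}
Let $\cC$ be a critical lamination, and let $\cR$ consist of the $K\in\cC$ which have only finitely many types. Then all types of members of $\cR$ lie in the set $F$ of Theorem \ref{key}, and $\cR$ is a critical lamination.
\end{thm}

\begin{proof}
{\it Step 1: the lamination axioms.} Suppose that $K$ has $J<\infty$ types, one of them outside $F$. After a translation, $K\in\cC_0$ and $\wh K\notin F$. Theorem \ref{key} then gives $2^{t-1}\le J2^{t/2}$ for infinitely many $t$, which is impossible.

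Clearly $\cR$ is invariant and contains the nondegenerate subcontinua of its members. Recall that $W_\dz(K)$ lies in a bounded neighborhood of $W(K)$. It follows that the members of $\cR$ of diameter at least $\dz$ lie in a finite set $F(\dz)$ of leaves of $\cC$.

If $K_i\in\cR$ and $K_i\to K\in\cK$, then $\wh K_i=\wh K$ for large $i$. Hence all types of $K$ lie in $F(\dz_0/2)$, and $\cR$ is closed. If $K,K'\in\cR$ and $K\cup K'\in\cC$, then $W(K\cup K')\subset W_{\dz_0/2}(K)\cup W_{\dz_0/2}(K')$, so $K\cup K'\in\cR$. Thus $\cR$ inherits (L2). Moreover, two distinct leaves of $\cR$ either lie in distinct leaves of $\cC$ or are disjoint. This gives (L3).

\smallskip
{\it Step 2: a measure on $T$.} By Lemma \ref{crit}, every $p>Q$ close to $Q$ satisfies
$$\lz\equiv\lz_p(\cC)<1,\qquad\lz^{-N_0}\le2^{1/4}.$$
Fix such a $p$. In the manner of Patterson \cite{pa}, put
$$m(\Gamma)=\lim_{\vartheta\uparrow1/\lz}\frac{\sum_k\vartheta^k\Mod_{p,k}(\Gamma)}{\sum_k\vartheta^kM_{p,k}},\qquad\Gamma\subset\cC_0,$$
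where the limit is taken along an ultrafilter. The denominator tends to infinity by \eqref{fekete}. So, in the situation of Lemma \ref{chain} with $E\subset S_l$,
\begin{equation}\label{mchain}
m(\Gamma)\le C\lz^{-l}\sum_{z\in E}\varphi(z)^pm(\Gamma_z).
\end{equation}
For $A\subset T$, write $\Gamma_A=\{K\in\cC_0:\wh K\in A\}$ and $m(A)=m(\Gamma_A)$.

We claim that $m(A\cup A')=m(A)+m(A')$ for disjoint compact sets $A,A'$. Call $x$ {\it shared} if $B_x$ meets a member of $\Gamma_A$ and a member of $\Gamma_{A'}$. By (W1), (L2) and compactness, the shared points form a subexponential set. Let $\rho$ be extremal for $\Mod_{p,k}(\Gamma_{A\cup A'})$. Since $\rho\le M_{p,k}^{1/p}$ and $\lz<1$, the sum $\ez_k$ of $\rho$ over the shared points tends to $0$. Removing these points and dividing by $1-\ez_k$, we obtain admissible functions for $\Gamma_A$ and $\Gamma_{A'}$ with disjoint supports. Hence
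$$\Mod_{p,k}(\Gamma_A)+\Mod_{p,k}(\Gamma_{A'})\le(1-\ez_k)^{-p}\Mod_{p,k}(\Gamma_{A\cup A'}),$$
and the claim follows.

Thus $m$ is a content on the compact subsets of $T$. By \cite[Sections 53--54]{ha}, there is a regular Borel probability measure $\sigma$ on $T$ with $\sigma({\rm int}\,A)\le m(A)\le\sigma(A)$ for all compact $A$.

\smallskip
{\it Step 3: $\sigma(T\setminus F)=0$.} Take $t$ as in Theorem \ref{key}, and put $l=N_0t$. For $E\subset S_l$, let $Y_E$ be the Borel set of those $L\in T\setminus F$ for which
$$\{z\in S_l\cap W(L):\ z^{-1}\in\Phi_t(z^{-1}L)\}=E.$$
Let $A\subset Y_E$ be compact, and let $A_j\downarrow A$ be compact neighborhoods of $A$. Each member of $\Gamma_A$ meets at least $2^{t-1}$ balls $B_z$, $z\in E$. By compactness, the same holds for $\Gamma_{A_j}$ when $j$ is large. By (W1) and \eqref{mchain},
$$\sigma(A)\le m(A_j)\le C\lz^{-l}2^{-tp}\sum_{z\in E}m(T\cap z^{-1}A_j).$$
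The set $T\cap z^{-1}A_j$ is compact, being a continuous image of $\Gamma_{A_j}\cap z\cC_0$. So we may replace $m$ by $\sigma$ on the right and let $j\to\infty$. Inner regularity gives
$$\sigma(Y_E)\le C\lz^{-l}2^{-tp}\sum_{z\in E}\sigma(z^{-1}Y_E).$$
If $L'\in z^{-1}Y_E$ with $z\in E$, then $z^{-1}\in\Phi_t(L')$, and $E$ is determined by $zL'$. So each $L'$ is counted for at most $2^{t/2}$ pairs $(E,z)$. Summing over $E$, we obtain
$$\sigma(T\setminus F)\le C\,2^{t/4}\,2^{-tp}\,2^{t/2}\le C2^{-t/4}\longrightarrow0.$$

\smallskip
{\it Step 4: criticality.} Let $K\in\cC_0\setminus\cR$. By (W2), there is $z$ with $|z|\ge l_0$, $B_z\cap K\ne\emptyset$ and $z^{-1}\wh K\notin F$. All members of a small compact neighborhood $\cU$ of $K$ in $\cC_0$ meet $B_z$, and their types at $z$ form a compact set $A\subset T\setminus F$. By \eqref{mchain}, $m(\cU)\le C(z)\sigma(A)=0$. Thus $\spt m\subset\cR_0$. By Lemma \ref{supp}, $\cR$ is nonempty and $\lz_Q(\cR)\ge\lz_p(\cR)\ge\lz_p(\cC)$. Let $p\downarrow Q$.
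\end{proof}

\begin{cor}\label{minimal}
There is a critical lamination $\cC$ which is minimal under inclusion. Its leaves form a single $G$-orbit, $T$ is finite, and $K\mapsto\wh K$ is locally constant. The stabilizer of each leaf $X$ is a one-ended quasiconvex subgroup with limit set $X$.
\end{cor}

\begin{proof}
The lamination $\cK$ is critical. Since $\cK$ is a separable metric space, the intersection $\cC$ of a chain of critical laminations is the intersection of a decreasing sequence $\cC^i$ of them. It satisfies (L1) and (L2).

Two distinct leaves of $\cC$ lie in distinct leaves of some $\cC^i$. Otherwise the leaves containing both would decrease to a member of $\cC$. Using the center at the first such $i$, we obtain (L3). A function admissible for $\Mod_{Q,l}(\cC_0)$ is admissible for $\cC_0^i$ when $i$ is large. So $\cC$ is nonempty and critical by \eqref{fekete}. Zorn's lemma now gives a minimal $\cC$.

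By Theorem \ref{fin}, $\cC=\cR$ and $T=F$. By Step 1 of its proof, $K\mapsto\wh K$ is locally constant. The subcontinua of the leaves in any one orbit therefore form a lamination. By subadditivity, one of these finitely many laminations is critical. So there is only one orbit.

The stabilizer $H$ of a leaf $X$ has at most $\#T$ orbits in $W(X)$. So $H$ is at finite Hausdorff distance from $W(X)$, and is quasiconvex with limit set $X$. It is one-ended because $X$ is connected.
\end{proof}

\section{An inequality of Poincar\'e type}

Fix $\cC$ as in Corollary \ref{minimal}, a leaf $X\in T$, and its stabilizer $H$. For $p\in(Q,Q+1]$ and $u\in C(X)$, put
$$\cM_p=\md_p(\cC_0),\qquad\cE_p(u)=\sum_{x\in G}\osc(u,B_x\cap X)^p.$$
By Lemma \ref{crit}, $\cM_p$ is finite and tends to infinity as $p\downarrow Q$.

Choose Borel maps $\pi_j:X\to H$, with $\pi_0=1$, such that $|\pi_j\xi-x|\le C$ whenever $x\in S_j$ and $\xi\in B_x$. Let $\Sigma$ be a finite symmetric generating set of $H$ which contains $(\pi_j\xi)^{-1}\pi_i\xi'$ whenever $|i-j|\le1$ and $d(\xi,\xi')\le4C_0a^{-j}$. For $f:H\to\mathbb R$, set
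$$\nabla f(h)=\sum_{s\in\Sigma}|f(hs)-f(h)|.$$

A probability measure $\theta$ on $X$ is {\it diffuse}, with constants $A\ge1$ and $\beta\in(0,1]$, if $\theta(B(\xi,r))\le Ar^\beta$ for all balls. Each nondegenerate continuum $K$ carries a probability measure with
\begin{equation}\label{frost}
\theta(B(\xi,r))\le2r/\diam K.
\end{equation}
To get one, push normalized Lebesgue measure forward by a Borel section of $d(\xi_0,\cdot):K\to[0,\diam K]$, where $\xi_0$ is an end of a diameter. Write
$$u[\theta](h)=\int u(h\xi)\,d\theta(\xi),\qquad h\in H.$$
Fix a diffuse $\theta_0$, and put $f_u=u[\theta_0]$. Since $(g\xi|g)=|g|-(\xi|g^{-1})+O(1)$,
\begin{equation}\label{north}
g\big(Z\setminus B(\xi_{g^{-1}},r)\big)\subset C(r)B_g\qquad(g\in G).
\end{equation}
Hence $f_u$ extends continuously to $H\cup X$, with boundary values $u$.

The following estimate resembles those of Bourgain, Brezis and Mironescu \cite{bbm}, with $1/\cM_p$ as the vanishing factor.

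\begin{thm}\label{poin}
There are $p_0>Q$ and $C$ such that, for all $p\in(Q,p_0)$ and $u\in C(X)$,
$$\sup_l\sum_{h\in H\cap S_l}[\nabla f_u(h)]^p\le C\,\frac{\cE_p(u)}{\cM_p}.$$
\end{thm}

We need two lemmas on diffuse measures. Call two measures {\it $r$-close} if they have a coupling supported in $\{d(\xi,\xi')\le r\}$.

\begin{lem}\label{aver}
Let $p\in[Q,Q+1]$, and let $f:H\to\mathbb R$ extend continuously to $X$ with boundary values $u$. Let $\theta,\theta'$ be diffuse with constants $A,\beta$. Let $w>0$ satisfy $w(hg)\le e^{\ez|g|}w(h)$ on $H$, where $\ez\le\ez_0(\beta)$. Then, in the norm of $\ell^p(H,w)$,
$$\|u[\theta]-f\|\le C\|\nabla f\|.$$
If $\theta$ and $\theta'$ are $a^{-j}$-close, then
$$\|u[\theta]-u[\theta']\|\le Ce^{-cj}\|\nabla f\|.$$
The constants depend on $A$ and $\beta$, but not on $p,f,w$ or $j$.
\end{lem}

\begin{proof}
Let $\Pi_j\phi(h)=\int\phi(h\pi_j\xi)\,d\theta(\xi)$. This is convolution with a probability measure supported in a ball of radius $j+C$, whose atoms are $\ls a^{-\beta j}$. Hyperbolic groups have the rapid decay property \cite{dlh}: convolution with a function supported in a ball of radius $j$ has norm on $\ell^2$ at most $C(1+j)^C$ times the $\ell^2$ norm of that function. So $\Pi_j$ has norm at most $C(1+j)^Ca^{-\beta j/2}$ on $\ell^2$.

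Interpolation with $\ell^1$ and $\ell^\infty$ gives exponential decay on $\ell^p$, uniformly for $p\in[Q,Q+1]$. The weight costs a factor of at most $Ce^{\ez j}$. Thus $\|\Pi_j\|\le Ce^{-cj}$ on $\ell^p(H,w)$. Now use
$$|u(h\xi)-f(h\pi_j\xi)|\le\sum_{i\ge j}\nabla f(h\pi_i\xi),$$
together with $|f(h\pi_j\xi)-f(h\pi_j\xi')|\le\nabla f(h\pi_j\xi)$ for $d(\xi,\xi')\le a^{-j}$.
\end{proof}

In particular, $\cE_p(u)<\infty$ implies $\nabla f_u\in\ell^p$. Indeed, let $f(h)$ be the value of $u$ at a point of $X$ nearest to $\xi_h$. Then $\nabla f\in\ell^p$, and $f_u-f\in\ell^p$ by the lemma.

\begin{lem}\label{move}
Let $K,K'\subset X$ be continua at Hausdorff distance at most $r<\frac1{10}\diam K$. If $\theta$ on $K$ is diffuse with constants $A,\beta$, then it is $Cr$-close to a measure on $K'$ which is diffuse with constants $CA,\beta$.
\end{lem}

\begin{proof}
Partition $K$ into cells around the points of a maximal $r$-separated set. Within distance $3r$ of each of these points, choose a subcontinuum of $K'$ of diameter at least $r$. Spread the mass of the cell over it as in \eqref{frost}. A ball of radius $s\le r$ receives mass $\ls Ar^\beta s/r\le As^\beta$. A ball of radius $s>r$ receives mass $\ls As^\beta$.
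\end{proof}

\begin{proof}[Proof of Theorem \ref{poin}]
Suppose the theorem fails. Then there are $p_i\downarrow Q$, $u_i$ and $l_i$ such that, with $f_i=f_{u_i}$,
$$\sum_{H\cap S_{l_i}}(\nabla f_i)^{p_i}=1,\qquad\cE_{p_i}(u_i)=\ez_i^2\cM_{p_i},\qquad\ez_i\to0.$$
Let $w_i(h)=\alpha_i\exp(-\ez_i\big||h|-l_i\big|)$, and let $\|\cdot\|_i$ be the norm of $\ell^{p_i}(H,w_i)$. Choose $\alpha_i\in(0,1]$ so that $\|\nabla f_i\|_i=1$. All limits in $i$ are taken along a fixed nonprincipal ultrafilter. We construct a critical lamination strictly smaller than $\cC$.

\smallskip
{\it Step 1: flat continua.} For diffuse $\theta,\theta'$, put $v_i=u_i[\theta]-u_i[\theta']$ and
$$D(\theta,\theta')=\lim_i\|v_i\|_i,\qquad\chi_{\theta,\theta'}=\lim_i\sum_{h\in H}w_i(h)|v_i(h)|^{p_i}\,\dz_{h^{-1}}.$$
The second limit is a weak limit of measures on $\overline G$, and has mass $D(\theta,\theta')^Q$. By Lemma \ref{aver}, $D$ is a finite pseudometric.

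For fixed $g\in H$, we have $u_i[g\theta](h)=u_i[\theta](hg)$, and $w_i(hg)/w_i(h)\to1$ uniformly in $h$. So $D$ is $H$-invariant and $\chi$ is $H$-equivariant. By H\"older's inequality, $\chi_{\theta,\theta'}$ is continuous in total variation when $\theta,\theta'$ vary with respect to $D$.

Call a nondegenerate continuum $K\subset X$ {\it flat} if $D$ vanishes on all pairs of diffuse measures carried by $K$. For flat $K,K'$, the quantities $D(K,K')$ and $\chi_{K,K'}$ are well defined. By Lemmas \ref{aver} and \ref{move}, the flat continua form a closed subset of $\cK$, on which $D$ is continuous.

Let $\cC'\subset\cC$ consist of the $G$-translates of flat continua. Since $K\mapsto\wh K$ is locally constant on $\cC$, the family $\cC'$ satisfies (L1). Moreover,
$$1=\|\nabla f_i\|_i\le\sum_{s\in\Sigma}\|u_i[s\theta_0]-u_i[\theta_0]\|_i.$$
So $X$ is not flat, and $\cC'\ne\cC$.

\smallskip
{\it Step 2: $\cC'$ satisfies (L2) and (L3).} A diffuse measure on $K\cup K'$ is a convex combination of diffuse measures on $K$ and on $K'$. So, if flat continua $K,K'$ intersect and $D(K,K')=0$, then their union is flat.

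Therefore two distinct leaves of $\cC'$ contained in $X$ either have $D>0$ or are disjoint. In the first case we take $\fc=\chi/D^Q$ as their center. Otherwise we take the natural center. We extend this definition by equivariance. For leaves of $\cC'$ lying in distinct leaves of $\cC$, we use the center given by $\cC$. This proves (L3).

For (L2), pairs with $K\cup K'\notin\cC$ are covered by (L2) for $\cC$. After a translation, the remaining pairs are flat and have $D>0$, and their small neighborhoods in $\cC'$ consist of flat continua. Fix $\eta>0$. Let $\cP_\dz$ be the compact set of pairs of flat continua with diameters at least $\dz$ and with $D\ge\eta$. It suffices to show that
$$E=\bigcup_{(K,K')\in\cP_\dz}W_\dz(K)\cap W_\dz(K')$$
is subexponential for each small $\dz$.

Each point of $E$ is within bounded distance of some $h\in H$. By quasiconvexity, there is $\dz'=\dz'(\dz)$ such that $h$ has the following property. For some pair $(K,K')$ and some $\Sigma$-geodesic from $1$ to $h$, all vertices $y$ of the geodesic satisfy $(y^{-1}K,y^{-1}K')\in\cP_{\dz'}$. Let $E_t$ be the set of $h$ of $\Sigma$-length $t$ with this property.

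The measures $\fc=\chi/D^Q$ of pairs in $\cP_{\dz'}$ form a compact set in total variation. Let $\bar\fc$ be the sum of a finite $\frac14$-net of this set, and let $\Psi^*=\{g:\bar\fc(O_R(g))\ge1/4\}$. Then $\Psi^*$ contains all the sets $\Psi_R(\fc)$, and has boundedly many points on each sphere.

Let $h\in E_t$, and let $y$ be the vertex at position $\lfloor t/2\rfloor$ on its geodesic. For a large fixed $R$, \eqref{dich} applied at $y$ gives $y\in\Psi^*$ or $h^{-1}y\in\Psi^*$. Also $y\in E_{\lfloor t/2\rfloor}$ and $y^{-1}h\in E_{\lceil t/2\rceil}$. Hence
$$\#E_t\le Ct\big(\#E_{\lfloor t/2\rfloor}+\#E_{\lceil t/2\rceil}\big).$$
So $\#E_t\le\exp(C\log^2t)$ for $t\ge2$, and (L2) follows.

\smallskip
{\it Step 3: $\cC'$ is critical.} For $\Gamma\subset\cC_0$, put $m(\Gamma)=\lim_i\md_{p_i}(\Gamma)/\cM_{p_i}$. Since $\cM_{p_i}\to\infty$, Lemma \ref{chain} gives $m(\Gamma)\le C\Mod_{Q,l}(\Gamma)$ for $l\ge l_0$. By Lemma \ref{supp}, it suffices to prove that $\spt m\subset\cC'$.

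Let $K\in\spt m$, choose $\gamma\in G$ with $\gamma K\subset X$, and let $\theta,\theta'$ be diffuse measures on $\gamma K$. Fix $\eta>0$. By Lemmas \ref{aver} and \ref{move}, $K$ has a neighborhood $\cU$ in $\cC_0$ with the following property. For each $K'\in\cU$, the set $\gamma K'$ lies in $X$ and carries probability measures $\theta_{K'},\theta'_{K'}$ such that
$$e_{i,K'}\equiv|u_i[\theta]-u_i[\theta_{K'}]|+|u_i[\theta']-u_i[\theta'_{K'}]|$$
satisfies $\|e_{i,K'}\|_i\le\eta$ for all $i\ge i_0$, with $i_0$ independent of $K'$.

Let $\Gamma_\zeta$ consist of the members of $\cC_0$ which meet $B(\zeta,r)$. Since $m(\cU)>0$, Lemma \ref{small} allows us to fix $r>0$ so that, for a set of $i$ in the ultrafilter,
$$\md_{p_i}(\cU)\ge\tfrac12m(\cU)\cM_{p_i},\qquad\md_{p_i}(\Gamma_\zeta)\le4^{-p_i}\md_{p_i}(\cU)\quad\mbox{for all }\zeta\in Z.$$
Fix such an $i\ge i_0$, and write $p=p_i$ and $p'=p/(p-1)$.

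Consider the indicator functions of the finite sets $A\subset G$ whose balls cover some $K'\in\cU$. By the Hahn--Banach theorem, the distance in $\ell^{p'}$ from $0$ to their convex hull is at most $\md_p(\cU)^{-1/p}$. So there is a random pair $(K',A)$ of this kind, taking finitely many values, such that $\phi(x)=P(x\in A)$ satisfies $\|\phi\|_{p'}\le2\md_p(\cU)^{-1/p}$. Pairing $\phi$ with admissible functions for $\Gamma_\zeta$, we get
$$P(K'\in\Gamma_\zeta)\le\|\phi\|_{p'}\md_p(\Gamma_\zeta)^{1/p}\le1/2.$$

For $h\in H$, put $g=h\gamma$, $Y_h=\gamma^{-1}X\setminus B(\xi_{g^{-1}},r)$ and
$$\rho_h(x)=\osc\big(u_i,\,g(B_x\cap Y_h)\big).$$
With probability at least $1/2$, we have $K'\subset Y_h$. In that case $\osc(u_i,gK')\le\sum_{x\in A}\rho_h(x)$, because $K'$ is connected. Taking expectations, we obtain
\begin{equation}\label{pt}
|u_i[\theta](h)-u_i[\theta'](h)|\le2\|\phi\|_{p'}\|\rho_h\|_p+2\,\mathbb E\,e_{i,K'}(h).
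\end{equation}

From now on, constants may depend on $r,\gamma$ and $\cU$, but not on $i$. By \eqref{dist} and \eqref{north}, $g$ multiplies distances in $Y_h$ by a factor comparable to $a^{-|h|}$, and $gY_h\subset CB_g$. So each nonempty set $g(B_x\cap Y_h)$ lies in a ball $B_y$ with $|y|=\max\{0,|h|+|x|-C\}$. For given $|h|$, each $y$ arises from boundedly many pairs $(h,x)$. Thus
$$\sum_{h\in H\cap S_l}\|\rho_h\|_p^p\le C\cE_p(u_i)\quad\mbox{for all }l.$$
Summing against $w_i$, we see that the $p$th power of the norm of the first term on the right of \eqref{pt} is at most
$$C\cM_p^{-1}\ez_i^{-1}\cE_p(u_i)=C\ez_i.$$
By Minkowski's inequality, the second term has norm at most $2\eta$. Hence $D(\theta,\theta')\le2\eta$ for all $\eta>0$, and $\gamma K$ is flat.

We have shown that $\cC'$ is a critical lamination strictly contained in $\cC$. This contradicts minimality.
\end{proof}

\section{Proof of Theorem \ref{t1}}

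For $U,V\subset X$, let $\Gamma(U,V)$ be the family of continua in $X$ which meet both sets. By \cite{bkq}, the boundary of a one-ended hyperbolic group is linearly connected. So any $\xi,\eta\in X$ are joined by a curve in $X$ of diameter at most $Cd(\xi,\eta)$. In particular, curves and continua give comparable moduli below. Also, since $X$ is doubling, the covers $\{B_x\cap X\}_{x\in S_k}$ and those of Definition \ref{clp} give comparable moduli.

\begin{lem}\label{cut}
Let $U,V\subset X$ be disjoint closed sets, and let $U',V'$ be nonempty compact subsets of their interiors in $X$. Then there are $k_0$ and $f:H\to[0,1]$ such that, for all $k\ge k_0$:

(i) $f(\pi_k\xi)\le1/4$ if $\dist(\xi,U')\le2C_0a^{-k}$, and $f(\pi_k\xi)\ge3/4$ if $\dist(\xi,V')\le2C_0a^{-k}$;

(ii) $\sup_l\sum_{H\cap S_l}(\nabla f)^Q\le C\Mod_{Q,k}(\Gamma(U,V))$.
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma(U,V)$. For large $k$, Lemma \ref{chain} gives
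\begin{equation}\label{up}
\md_p(\Gamma)\le C(k)+C\Mod_{p,k}(\Gamma)\cM_p.
\end{equation}
For $p\in(Q,p_0)$, let $\rho$ be admissible with $\sum\rho^p\le2\md_p(\Gamma)$. Let $\tilde\rho(x)$ be the sum of $\rho(y)$ over $|y|=|x|$ with $B_y\cap CB_x\ne\emptyset$. Define $u_p(\xi)$ as the minimum of $1$ and $\inf\sum_j\tilde\rho(x_j)$. The infimum is over chains of successively intersecting sets $B_{x_j}\cap X$ from $U$ to $\xi$.

Then $\osc(u_p,B_x\cap X)\le\tilde\rho(x)$, which tends to $0$ as $|x|\to\infty$. So $u_p$ is continuous, vanishes on $U$, and satisfies $\cE_p(u_p)\ls\md_p(\Gamma)$. By linear connectedness, a chain from $U$ to $V$ gives a member of $\Gamma$ inside $\bigcup CB_{x_j}$. Hence $u_p=1$ on $V$.

By \eqref{north}, the functions $f_{u_p}$ satisfy (i), with $k_0$ independent of $p$. Let $f$ be a pointwise limit of them along a sequence $p\downarrow Q$. Then (ii) follows from Theorem \ref{poin}, \eqref{up} and $\cM_p\to\infty$.
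\end{proof}

\begin{lem}\label{two}
If $U,V\subset X$ are disjoint closed sets with nonempty interiors, then
$$0<\inf_k\Mod_{Q,k}(\Gamma(U,V))\le\sup_k\Mod_{Q,k}(\Gamma(U,V))<\infty.$$
Moreover, $\sup_kM_{Q,k}<\infty$.
\end{lem}

\begin{proof}
The function $f$ of Lemma \ref{cut} is not constant, so (ii) gives the lower bound.

For $x\in S_k$ with $B_x\cap X\ne\emptyset$, choose $\xi$ in this set and put $\rho(x)=2\nabla f(\pi_k\xi)$. By (i) and the choice of $\Sigma$, this function is admissible for $\Mod_{Q,k}(\Gamma(U',V'))$ when $k\ge k_0$. By (ii), used at level $k_0$, $\sum\rho^Q$ is bounded independently of $k$. Any two disjoint nonempty compact sets can serve as $U',V'$, so the upper bound follows.

This applies to each of the finitely many leaves in $T$. The family $\cC_0$ is covered by finitely many families $\Gamma(U,V)$ in these leaves, which gives the last claim.
\end{proof}

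\begin{proof}[Proof of Theorem \ref{t1}]
We verify Definition \ref{clp} for $X$. Let $A,B$ be disjoint continua, with $r=\diam A\le\diam B$ and $R=\dist(A,B)$, and let $a^{-k}\le r$.

If $R/r$ is large, Lemmas \ref{small} and \ref{two} bound $\Mod_{Q,k}(\Gamma(A,B))$ by $C[\log(R/r)]^{1-Q}$. Otherwise, cover $A$ by balls of radius $R/C$, in number bounded in terms of $r/R$. If $a^{-k}\le R/C$, apply Lemma \ref{small} to each of them. If not, put weight $1$ on each $B_x$, $x\in S_k$, which meets $A$. This proves the upper estimate.

For the lower estimate we use the reduction to balls in \cite[Section 2]{bk13}. By that result, it suffices to find, for each $b>0$, constants $c(b),C(b)>0$ with the following property. If $B^1,B^2$ are balls of radius $r$ in $X$ with $\dist(B^1,B^2)\le br$, and $a^{-k}\le r$, then the curves of diameter at most $C(b)r$ joining them have modulus at least $c(b)$ at level $k$.

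Let $\xi$ be the center of $B^1$, choose $j$ with $a^{-j}\sim r$, and put $h=\pi_j\xi$. If $k-j$ is bounded in terms of $b$, a single curve given by linear connectedness suffices. So assume that $k-j$ is large.

By \eqref{dist}, $h^{-1}B^1$ and $h^{-1}B^2$ contain balls of $X$ whose radius depends only on $b$. Hence they contain disjoint closed balls $U,V$ from a finite collection depending only on $b$. By Lemma \ref{two}, $\Mod_{Q,k-j}(\Gamma(U,V))\ge c(b)$. By Lemma \ref{small}, at least half of this lower bound remains after we discard the continua meeting $B(\xi_{h^{-1}},r')$, for a small $r'=r'(b)$. Outside this ball, $h$ multiplies distances by a factor comparable to $r$. So the images of the remaining continua join $B^1$ to $B^2$, have diameter at most $C(b)r$, and have modulus at least $c(b)$ at level $k$.

Thus $X$, and hence $\partial H$, has the combinatorial $Q$-Loewner property. Finally, $\Cdim\partial H\le Q$ by quasiconvexity. The reverse inequality follows from Lemma \ref{two} and the theorem of Keith--Kleiner and Carrasco, applied to $X$.
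\end{proof}

\section{Triviality and nontriviality}

\begin{proof}[Proof of Theorem \ref{t2}]
{\it Triviality.} Let $1\le p\le Q$, $q<\infty$ and $u\in\dot B^{n/p}_{p,q}(X)$. The value of \eqref{besov} at $r$ is at most a constant times its value at any point of $[r,2r]$. Since $q<\infty$, it tends to $0$ as $r\to0$.

Let $u_k(\xi)$ be the mean of $u$ on $B(\xi,a^{-k})\cap X$. If $B_x$ meets $X$, let $\rho(x)$ be the mean of $|u(\xi)-u(\eta)|$ over $(2B_x\cap X)^2$. Otherwise let $\rho(x)=0$. By Ahlfors regularity, $\|\rho\|_{\ell^p(S_k)}$ is at most a constant times the value of \eqref{besov} at $r=Ca^{-k}$. Hence
$$e_j\equiv\sup_{k\ge j}\|\rho\|_{\ell^Q(S_k)}\longrightarrow0.$$
For $x\in S_k$ and $\xi,\xi'\in B_x\cap X$, we have
$$|u_k(\xi)-u_k(\xi')|+|u_k(\xi)-u_{k+1}(\xi)|\ls\rho(x).$$

We claim that $|u_j(\xi)-u_j(\xi')|\ls e_{j-C}$ for all $\xi,\xi'\in X$. This is clear if $d(\xi,\xi')\le10a^{-j}$. Otherwise, let $U,V$ be the closed balls of radius $a^{-j}$ about $\xi,\xi'$. By Lemma \ref{two}, for each $k>j$ there is $K\in\Gamma(U,V)$ with
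$$\osc(u_k,K)\ls\sum_{x\in S_k,\ B_x\cap K\ne\emptyset}\rho(x)\le C(U,V)e_k.$$
Take a subcontinuum of $K$ of diameter at least $a^{-j}$ within distance $2a^{-j}$ of $\xi$. Take $\theta$ on it as in \eqref{frost}. By H\"older's inequality,
$$\int|u_k-u_j|\,d\theta\ls\sum_{i\ge j}\sum_{x\in S_i}\theta(B_x)\rho(x)\ls\sum_{i\ge j}a^{(j-i)/Q}e_j\ls e_j.$$
The same estimate holds near $\xi'$. Hence $|u_j(\xi)-u_j(\xi')|\le Ce_{j-C}+C(U,V)e_k$, and letting $k\to\infty$ proves the claim. Since $u_j\to u$ almost everywhere, $u$ is constant.

\smallskip
{\it Nontriviality.} We have $\|u\|_{\dot B^{n/p}_{p,p}(X)}^p\ls\cE_p(u)$, and finiteness of $\cE_p(u)$ persists as $p$ increases. So the functions $u_p$ in the proof of Lemma \ref{cut} show that $\dot B^{n/p}_{p,p}(X)$ is nontrivial for every $p>Q$.

Finally, take $f$ from Lemma \ref{cut}, with $U',V'$ closed balls, and put $g_j=(\nabla f)\circ\pi_j$. Then $\|g_j\|_{L^Q(X)}\ls a^{-jn/Q}$. So $u=\lim_jf\circ\pi_j$ exists almost everywhere, with $u\le1/4$ on $U'$ and $u\ge3/4$ on $V'$. Outside a null set,
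$$|u(\xi)-u(\eta)|\le2\sum_{j\ge k}[g_j(\xi)+g_j(\eta)]\quad\mbox{whenever }d(\xi,\eta)\le a^{-k}.$$
This is a pointwise estimate of the kind used in \cite[Theorem 1.2]{gkz}. Integrating it shows that \eqref{besov} is bounded for $p=Q$ and $s=n/Q$. Thus $u\in\dot B^{n/Q}_{Q,\infty}(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Every one-ended quasiconvex subgroup satisfies $p(H)\le\Cdim\partial H\le\Cdim\partial G$. Theorem \ref{t2} gives a subgroup with equality throughout. This proves (i).

Such groups are nonamenable, so $b_1^{(2)}(H)=0$ if and only if $\ell_2H^1(H)=0$. If $\Cdim\partial G<2$, then $\ell_2H^1(H)\ne0$ for all $H$. If $\Cdim\partial G\ge2$, then $\ell_2H^1(H)=0$ for the subgroup of Theorem \ref{t2}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
It suffices to show that the subgroup $H$ of Theorem \ref{t1} has finite index. In case (i) this is immediate.

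In case (ii), $b_1^{(2)}(G)=0$ by \cite{lu}. So $Q\ge2$, and $b_1^{(2)}(H)=0$ by Theorem \ref{t2}. Since $H$ is torsion-free, hyperbolic and of cohomological dimension at most $2$, its Euler characteristic equals $b_2^{(2)}(H)\ge0$. Nontrivial finitely generated subgroups of $G$ have nonpositive Euler characteristic \cite{fh}, so that of $H$ is zero. By \cite{mu}, every finitely generated noncyclic subgroup of $G$ with Euler characteristic zero has finite index.
\end{proof}

\end{document}
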